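# Finiteness of the exotic relations for the elliptic dilogarithm

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $E$ be an elliptic curve over a number field $F$. The conjectures of Bloch and Beĭlinson describe $L(E,2)$ by means of a regulator, defined on the integral part of $K_2(E)$ and taking values in a real vector space of dimension $[F:\mathbf Q]$. They predict in particular that this regulator is injective, which is not known for any $E$. We study this prediction for the classes that Bloch [Bl] built from torsion points, allowing torsion points of all orders and all fields $F$ at once.

### 0.1. Exotic relations

Let $E$ be an elliptic curve over $\overline{\mathbf Q}$, with invariant $j$. Put $\mathbf e(x)=e^{2\pi ix}$, and let $\overline B_n$ be the $n$-th periodic Bernoulli function.

For each embedding $\sigma:\overline{\mathbf Q}\to\mathbf C$, write $E^\sigma(\mathbf C)=\mathbf C/\Lambda_\sigma$ with $\Lambda_\sigma$ of covolume $1$, and let $\langle\cdot,\cdot\rangle$ be the intersection pairing. A finite place $w$ of $\overline{\mathbf Q}$ is a *Tate place* if $|j|_w>1$. The Tate uniformization at such a place gives a surjection, defined up to sign,
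$$v_w:E_{\rm tors}\to\mathbf Q/\mathbf Z,\qquad u \bmod q^{\mathbf Z}\mapsto \log|u|_w/\log|q|_w .$$

Let $k\ge1$, and let $\xi=\sum n_P[P]$ be a divisor on $E_{\rm tors}$ with real coefficients. Consider the two conditions
$$\sum_P n_P\sum_{\lambda\in\Lambda_\sigma\setminus0}\mathbf e(\langle\lambda,\sigma P\rangle)\,\frac{\lambda^{\otimes k}}{|\lambda|^{2k+2}}=0\qquad\text{for every }\sigma, \tag{1}$$
$$\sum_P n_P\,\overline B_{k+2}(v_w(P))=0\qquad\text{for every Tate place }w. \tag{2}$$
The sum (1) lies in $\Lambda_\sigma^{\otimes k}\otimes\mathbf C$. For $k=1$ it is the complex elliptic dilogarithm of $\xi$, and (2) is the integrality condition of Bloch and Grayson [BG].

Both conditions are satisfied by the *parity and distribution relations*
$$[-P]-(-1)^k[P],\qquad [P]-n^k\sum_{nQ=P}[Q]\qquad(n\ge1). \tag{3}$$

**Definition.** The space $\mathrm{Ex}_k(E)$ of *exotic relations* of weight $k$ is the space of solutions of (1) and (2), modulo the span of (3).

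The first exotic relations were found numerically in [BG]. The best known is $2D_E(2P)=3D_E(P)$, where $D_E$ is the elliptic dilogarithm and $P$ is a suitable point of order $5$ on $E=X_1(11)$. It was proved by Bertin [Ber], and again by Brunault [Br, Théorème 8 and its corollary]. Other examples and methods appear in [GL] and [Mel].

### 0.2. Two finiteness theorems

**Theorem 1.** *If $E$ has no complex multiplication, then $\bigoplus_{k\ge1}\mathrm{Ex}_k(E)$ is finite-dimensional.*

**Theorem 2.** *Let $d\ge1$. For all but finitely many $j\in\overline{\mathbf Q}$ of degree at most $d$, the curve with invariant $j$ satisfies $\mathrm{Ex}_k(E)=0$ for every $k\ge1$.*

Thus the non-CM curves of degree at most $d$ carry only finitely many independent exotic relations altogether.

*Remarks.*

1. No bound is imposed on the orders of the torsion points, on their number, or on their fields of definition.
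2. For a CM curve, $\mathrm{Ex}_1(E)$ is infinite-dimensional (Remark 6).
3. Theorem 2 is an elliptic analogue of Bass's theorem on cyclotomic units [Ba].
4. The proof of Theorem 2 assumes neither Serre's uniformity conjecture nor a uniform bound for isogenies. It does not determine the exceptional set effectively.

### 0.3. Application to Beĭlinson's conjecture

Let $K_2^{(2)}(E)=H^2_{\mathcal M}(E,\mathbf Q(2))$ be the kernel of the tame symbols on $K_2(\overline{\mathbf Q}(E))\otimes\mathbf Q$. Let $\mathcal B(E)$ be the subspace of those classes which are combinations of symbols $\{f,g\}$, with the divisors of $f$ and $g$ supported on $E_{\rm tors}$. It is spanned by Bloch's elements $\beta(P)$, $P\in E_{\rm tors}$ (Section 1.1).

**Theorem 3.** *Let $d\ge1$. For all but finitely many $j$ of degree at most $d$, the curve $E$ with invariant $j$ has the following properties.*

1. *The relations (3), with $k=1$, generate all linear relations between the $\beta(P)$.*
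2. *For every number field $F$ and every model $E_F$ of $E$ over $F$, Beĭlinson's regulator is injective on $\big(\mathcal B(E)\cap K_2^{(2)}(E_F)_{\mathbf Z}\big)\otimes\mathbf R$.*

*For every curve without complex multiplication, both statements hold up to a kernel of finite dimension, bounded independently of $F$.*

*Remarks.*

1. Here $K_2^{(2)}(E_F)_{\mathbf Z}$ denotes the integral part. The theorem says nothing about classes outside $\mathcal B(E)$. It does not prove that the integral part is finite-dimensional, nor does it compare Bloch's elements with $L(E,2)$. See [GHLL] for recent work on that comparison.
2. For general $k$, conditions (1) and (2) express the vanishing of the regulators and of the boundary of the Eisenstein symbol in $H^{k+1}_{\mathcal M}(E^k,\mathbf Q(k+1))$; see [Be], [De] and [SS].

### 0.4. Plan

Section 1 recalls Bloch's elements, deduces Theorem 3 from Theorems 1 and 2, and turns exotic relations into functions on primitive vectors. Theorem 1 is proved in Section 2. Section 3 estimates the Galois orbits of primitive vectors. In Section 4 the product formula shows that every orbit not meeting a Tate place contains a short period. Section 5 proves Theorem 2, by showing that the term of (1) attached to this period cannot be cancelled.

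## 1. Reminders on Bloch's elements

The material in this section is known. We include short proofs in order to fix normalizations.

### 1.1. Construction by averaging

Divisor classes on $E\times E$ act on $K_2^{(2)}(E)$. This has two consequences.

First, translation $t_a$ by a torsion point acts trivially, because its graph is equivalent to the diagonal modulo torsion.

Second, $[n]^*$ acts as multiplication by $n$. Indeed, the graph of $[n]$ is equivalent to $n$ times the diagonal plus horizontal and vertical divisors. The latter act through $K_2(\overline{\mathbf Q})\otimes\mathbf Q$, which vanishes by [Ga], or through $H^0_{\mathcal M}(\overline{\mathbf Q},\mathbf Q(1))=0$.

For $f,g$ with divisors supported on $E[N]$, put, as in [Br, Proposition 44],
$$S(f,g)=N^{-2}\sum_{a\in E[N]}t_a^*\{f,g\}.$$
By Weil reciprocity this class lies in $K_2^{(2)}(E)$. It is independent of $N$, and it vanishes if $f$ or $g$ is constant. It is unchanged when $f$ and $g$ are translated by the same point of $E[N]$.

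The augmentation ideal of $\mathbf Q[E[N]]$ is generated by an idempotent. Hence $S$ factors through the convolution $(f)*(g)^-=\sum\operatorname{ord}_P(f)\operatorname{ord}_Q(g)[P-Q]$. We obtain a linear map $\beta:\mathbf Q[E_{\rm tors}]\to K_2^{(2)}(E)$ with
$$\beta([0])=0,\qquad S(f,g)=\beta\big((f)*(g)^-\big).$$
Its image is $\mathcal B(E)$, since a class in $\mathcal B(E)$ equals its own average.

Antisymmetry of symbols gives $\beta(-P)=-\beta(P)$. The identity $[n]^*S(f,g)=S([n]^*f,[n]^*g)$ gives $n\beta(\xi)=n^2\beta([n]^*\xi)$. So $\beta$ kills the relations (3) for $k=1$.

### 1.2. Local regulators

**Lemma 4.** *Let $k=1$. Up to nonzero constants, the left side of (1) is the regulator of $\beta(\xi)$ at $\sigma$. The left side of (2) also depends only on $\beta(\xi)$.*

*Proof.* The first assertion is [Br, Propositions 17 and 24].

At a Tate place, let $\ell_f(t)$ be the logarithm of the Gauss norm of $f$ on the circle $|u|=|q|^t$. It is a continuous piecewise affine function on $\mathbf R/\mathbf Z$. Put $\partial_w\{f,g\}=\int_0^1\ell_f\,\ell_g'\,dt$.

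If $f+g=1$, then at each point we have $\ell_f=0$, $\ell_g=0$ or $\ell_f=\ell_g$. Hence $\ell_f\ell_g'=\ell_g\ell_f'$ almost everywhere, and integration by parts gives $\partial_w\{f,g\}=0$. So $\partial_w$ is defined on $K_2(\overline{\mathbf Q}(E))$.

We have $\ell_f''=\log|j|_w\sum\operatorname{ord}_P(f)\,\delta_{v_w(P)}$. Parseval's formula then shows that $\partial_w\beta(\xi)$ is a nonzero constant times the left side of (2). ∎

*Proof of Theorem 3, assuming Theorems 1 and 2.* By Lemma 4, any $\xi$ with $\beta(\xi)=0$ satisfies (1) and (2). Condition (2) holds whenever $\beta(\xi)$ is integral ([BG], [SS]). So an integral class with zero regulator also comes from a solution of (1) and (2). Both kernels in Theorem 3 therefore have dimension at most $\dim\mathrm{Ex}_1(E)$. ∎

### 1.3. The horospherical transform, after Kubert and Beĭlinson

Put $T=\operatorname{Hom}(E_{\rm tors},\mathbf Q/\mathbf Z)=\prod_pT_p\cong\widehat{\mathbf Z}^2$. Let $\Sigma=\prod_p\Sigma_p$ be its set of primitive vectors, with the invariant probability measure $\operatorname{vol}=\prod_p\operatorname{vol}_p$.

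The vectors $\pm v_w$ lie in $\Sigma$; we call them *Tate vectors*. Each $\sigma$ gives a map
$$\iota_\sigma:\Lambda_\sigma\to T,\qquad \iota_\sigma(\lambda)(P)=\langle\lambda,\sigma P\rangle,$$
which identifies $T$ with the profinite completion of $\Lambda_\sigma$.

Choose a model of $E$ over $K=\mathbf Q(j)$. The group $\Gamma=\operatorname{Gal}(\overline{\mathbf Q}/K)$ acts on $T$ and permutes the Tate vectors. For $g\in\Gamma$ we have $\Lambda_{\sigma g}=\Lambda_\sigma$ and
$$\iota_{\sigma g^{-1}}=g\circ\iota_\sigma . \tag{4}$$

For a divisor $\xi$ and $v\in T$, put $\widehat\xi(v)=\sum n_P\,\mathbf e(v(P))$. For $v\in\Sigma$, put
$$\phi_\xi(v)=\sum_Pn_P\overline B_{k+2}(v(P))=-\frac{(k+2)!}{(2\pi i)^{k+2}}\sum_{m\ne0}\frac{\widehat\xi(mv)}{m^{k+2}} .$$

**Lemma 5** (cf. [Ku], [Be]). *The kernel of $\xi\mapsto\phi_\xi$ is spanned by the relations (3).*

*Proof.* These relations lie in the kernel, by the parity and multiplication formulas for $\overline B_{k+2}$.

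For the converse we may use complex coefficients, and assume that $\xi$ is supported on $E[N]$ and has parity $(-1)^k$. On functions on $T/NT$, define $([m]\Phi)(v)=\Phi(mv)$. For $n\ge2$, put
$$Z_n=\sum_{m\ge1}m^{-n}[m],\qquad\text{so that}\qquad Z_n^{-1}=\prod_p\big(1-p^{-n}[p]\big).$$
If $\phi_\xi=0$, then $Z_{k+2}\widehat\xi$ vanishes on the primitive classes. It is therefore a sum, over $p\mid N$, of functions supported on $pT$.

The operators $[\ell]$, for primes $\ell\ne p$, preserve the property of being supported on $pT$. Hence
$$\widehat\xi=\sum_{p\mid N}\big(1-p^{-k-2}[p]\big)\widehat{\xi_p},$$
with $\widehat{\xi_p}$ supported on $pT$. The $p$-th term is $-p^{-k-2}$ times the transform of the divisor $p_*\xi_p-p^k\,p^*p_*\xi_p$. This divisor is a combination of relations (3). ∎

Group the terms of (1) according to the primitive vectors of $\Lambda_\sigma$. Lemma 5 then embeds $\mathrm{Ex}_k(E)$ in the space $\mathcal N_k$ of locally constant functions $\phi:\Sigma\to\mathbf R$ which have parity $(-1)^k$, vanish at the Tate vectors, and satisfy
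$$\sum_{\lambda\in\Lambda_\sigma\ \rm primitive}\phi(\iota_\sigma\lambda)\,\frac{\lambda^{\otimes k}}{|\lambda|^{2k+2}}=0\qquad\text{for every }\sigma. \tag{5}$$
We prove Theorems 1 and 2 for $\mathcal N_k$. Tensors are given the Euclidean norm, so that $|\lambda^{\otimes k}|=|\lambda|^k$.

## 2. The case of a fixed curve

*Proof of Theorem 1.* Fix $\sigma$ and regard $\Lambda=\Lambda_\sigma$ as a subgroup of $T$. By Serre's theorem [Se], the image of $\Gamma$ contains $G=\{g\in\mathrm{GL}(T):g\equiv1\bmod N\}$ for some $N$. The orbits of $G$ on $\Sigma$ are the classes modulo $N$. Choose a finite set $S_0$ of primitive vectors of $\Lambda$ meeting each class. By (4), every $\phi\in\mathcal N_k$ satisfies
$$\sum_{\lambda\ \rm primitive}\phi(g\lambda)\,\frac{\lambda^{\otimes k}}{|\lambda|^{2k+2}}=0\qquad(g\in G). \tag{6}$$

*Each $\mathcal N_k$ is finite-dimensional.* For primitive $\lambda,\lambda'$, put
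$$\Psi_{\lambda,\lambda'}(\phi,\psi)=\int_G\phi(g\lambda)\psi(g\lambda')\,dg .$$
This form is a tensor product of local forms. Suppose that $\lambda'\ne\pm\lambda$.

At each prime $p$, the linear map $g\mapsto(g\lambda,g\lambda')$ carries the Haar measure of $G_p$ to a measure with locally constant density on $T_p^2$. So the local form depends only on the averages of its arguments modulo a fixed power of $p$.

If $p\nmid N\det(\lambda,\lambda')$, the local form is the average over pairs of vectors spanning distinct lines modulo $p$. The corresponding operator is the identity on constants and has norm $1/p$ on their orthogonal complement.

It follows that, given $\eta>0$, there is an integer $M$ such that $|\Psi_{\lambda,\lambda'}(\phi,\phi)|\le\eta\|\phi\|_2^2$ for all $\phi$ orthogonal to the functions defined modulo $M$.

Choose a finite symmetric set $S\supset S_0$ of primitive vectors with
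$$\sum_{\lambda\notin S}|\lambda|^{-k-2}<c:=\min_{\lambda\in S_0}|\lambda|^{-k-2}.$$
Choose $\eta$ with $\eta\sum_{\lambda\in S}|\lambda|^{-k-2}<c$. Then choose one $M$ valid for all non-proportional pairs in $S$.

Suppose that a nonzero $\phi\in\mathcal N_k$ is orthogonal to the functions modulo $M$. Scale it so that its largest mean square on a class modulo $N$ is $1$, attained on the class of $\lambda_0\in S_0$. Then $\|\phi\|_2\le1$, and $|\Psi_{\lambda_0,\lambda}(\phi,\phi)|\le1$ for all $\lambda$.

Multiply (6) by $\phi(g\lambda_0)$ and integrate over $G$. The terms $\pm\lambda_0$ contribute a tensor of norm at least $2c$. The others contribute less than $2c$, a contradiction. So averaging modulo $M$ is injective on $\mathcal N_k$.

*For large $k$ we have $\mathcal N_k=0$.* Suppose that $\phi\in\mathcal N_k$ has $\max|\phi|=1$. Write a point where the maximum is attained as $g\lambda_0$, with $g\in G$ and $\lambda_0\in S_0$. Let $\pm\lambda_1,\dots,\pm\lambda_r$ be the other primitive vectors of length at most $2|\lambda_0|$.

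For $1\le i\le r$, let $l_i$ be a real linear form of norm $1$ vanishing at $\lambda_i$. Let $l_0$ be the form of norm $1$ with $l_0(\lambda_0)=|\lambda_0|$. For $k\ge r$, apply $l_1\otimes\dots\otimes l_r\otimes l_0^{\otimes(k-r)}$ to (6). This gives
$$\prod_{i=1}^r\frac{|l_i(\lambda_0)|}{|\lambda_0|}\le\sum_{|\lambda|>2|\lambda_0|}\Big(\frac{|\lambda_0|}{|\lambda|}\Big)^{k+2}.$$
The left side is positive and independent of $k$, while the right side tends to $0$. Since $S_0$ is finite, $k$ is bounded. ∎

*Remark 6.* Let $E$ have an endomorphism $\alpha\notin\mathbf Z$, of degree $n$ and trace $t\ne0$. There are no Tate places. Substituting $\overline\alpha\lambda$ and $\alpha\lambda$ for $\lambda$ shows that
$$\xi=n\,\alpha^*[P]+n\,\overline\alpha^*[P]-t[P]$$
satisfies (1) with $k=1$.

Take $P$ of large prime order $\ell$, with $\ell$ inert in $\mathbf Q(\alpha)$. Fix $v$ modulo $n$, and average $\phi_\xi(v)$ over the classes modulo $\ell$ with $v(P)=x\ne0$. The result is a constant minus $t\overline B_3(x)$. So $\phi_\xi$ is not defined modulo any integer prime to $\ell$. As $\ell$ varies, this shows that $\mathrm{Ex}_1(E)$ is infinite-dimensional.

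## 3. Galois orbits of primitive vectors

From now on $E$ has no complex multiplication and $[K:\mathbf Q]\le d$. Put $h=\max(3,h(j))$, where $h(j)$ is the absolute logarithmic height. Implied constants depend only on $d$. We write $h^{o(1)}$ for a quantity which is $\ll_{d,\varepsilon}h^\varepsilon$ for every $\varepsilon>0$, and $h^{-o(1)}$ for the inverse of such a quantity.

Over $\mathbf Q$, Bourdon [Bo] showed that a torsion point of order $N$ has degree $\gg_\varepsilon N^{2-\varepsilon}$. Over fields of degree $d$, isogenies of large degree cannot yet be excluded. We show that they are the only cause of small orbits on $\Sigma$. The ramification arguments go back to Serre [Se]; compare also [Fu].

### 3.1. Results used

**(A)** The image of $\Gamma$ has index $\ll h^\gamma$ in $\mathrm{GL}(T)$, for an absolute constant $\gamma$ (Lombardo [Lo]).

**(B)** A congruence subgroup of $\mathrm{SL}_2(\mathbf Z)$ containing $-1$ has level at most its index. Indeed, the level is one of its cusp widths (Larcher [La]).

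**(C)** Two isogenous elliptic curves $E_1,E_2$ over a number field of degree $n$ are linked by an isogeny of degree at most
$$10^7n^2\big(\max(h_{\rm Fal}(E_1),985)+4\log n\big)^2,$$
where $h_{\rm Fal}$ is the stable Faltings height (Gaudron and Rémond [GR, Théorème 1.4]).

**(D)** For each prime $p$, the index of the image of $\Gamma$ in $\mathrm{GL}(T_p)$ is bounded in terms of $p$ and $d$ (Cadoret and Tamagawa [CT]; see [CP, Theorem 2.3]).

**(E)** Let $p$ be a prime, large in terms of $d$. A non-cuspidal point of $X_0(p)$ over a field of degree at most $d$ cannot reduce to the same cusp at all the primes above $3$. This is the formal immersion theorem behind Merel's bound for torsion ([Mer], [Pa]).

For two commensurable lattices $L,L'\subset T\otimes\mathbf Q$, let $\delta(L,L')$ be the least index in $L$ of a rational multiple of $L'$.

Given an open subgroup $\Gamma'\subset\Gamma$ and $v\in\Sigma$, let $M(v)$ be the largest integer $M$ such that $\widehat{\mathbf Z}v+MT$ is stable under $\Gamma'$. Call this lattice $L_v$. It has index $M(v)$ in $T$, and it depends only on the orbit $\pm\Gamma'v$.

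**Proposition 7.** *There are an open subgroup $\Gamma'\subset\Gamma$ and an integer $N\ll h^{\gamma+1}$ with the following properties.*

1. *Each orbit $\pm\Gamma'v\subset\Sigma$ is a union of classes modulo $N$, and has volume at least $h^{-o(1)}/M(v)$.*
2. *The number of lattices $L_v$ is $h^{o(1)}$.*
3. *Any three of these lattices satisfy*
$$\delta(L_1,L_2)\le h^{2+o(1)},\qquad \delta(L_1,L_2)\,\delta(L_1,L_3)\,\delta(L_2,L_3)\le h^{4+o(1)}.$$

### 3.2. Local study

Let $\Gamma^{(2)}\subset\Gamma$ be the subgroup fixing every quadratic extension of $K$. Let $\Gamma_{(p)}\subset\Gamma^{(2)}$ be the subgroup acting trivially on $T_\ell$ for all primes $\ell>p$. Let $H_p$ be its image in $\mathrm{GL}(T_p)$. We fix $p_0$, sufficiently large in terms of $d$.

**Lemma 8.** *For $p\le p_0$, the group $H_p$ contains an open subgroup of $\mathrm{SL}(T_p)$ depending only on $p$ and $d$. In particular, $\operatorname{vol}_p(H_pv)\gg1$ for $v\in\Sigma_p$.*

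*Proof.* By (D), the image of a Sylow $p$-subgroup of $\Gamma$ contains $W=1+p^n\operatorname{End}(T_p)$, with $n\ge2$ depending only on $p$ and $d$.

For $\ell>p$, the image of this Sylow subgroup in $\mathrm{GL}(T_\ell)$ is a finite $p$-group with a faithful two-dimensional representation in characteristic $0$. Such a group is metabelian. So the second derived group of the Sylow subgroup lies in $\Gamma_{(p)}$. Thus $H_p$ contains the second derived group of $W$, which is open in $\mathrm{SL}(T_p)$. ∎

Now let $p>p_0$, and let $w\mid p$ be a place of $\overline{\mathbf Q}$. The inertia group at $w$ has a unique subgroup $I_w$ of index $12$ containing wild inertia. It lies in $\Gamma^{(2)}$. Its completed fixed field $\mathcal K$ has absolute ramification index $e\le12d$, and $E$ is semistable over $\mathcal K$.

*The image of $I_w$ in $\mathrm{GL}(T_p)$ is contained in $H_p$.* For good reduction this is clear. For multiplicative reduction the image is triangular, so its order involves only primes $\le p$. On the other hand, the image of $I_w$ in $\mathrm{GL}(T_\ell)$ is pro-$\ell$ for $\ell>p$. The claim follows by coprimality.

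**Lemma 9.** *Suppose that $E$ is supersingular over $\mathcal K$. Then $I_w$ stabilizes at most one line of $T/pT$. For $v\in\Sigma_p$ we have $\operatorname{vol}_p(I_wv)\gg1/p$. If $v \bmod p$ does not lie in a stable line, then $\operatorname{vol}_p(I_wv)\gg1$.*

*Proof.* Put $V=E[p]$, so that $T/pT=V^*$. Let $\mathfrak g\subset\operatorname{End}(V)$ be the space of those $X$ for which $1+pX$ lies in the image of $I_w$ on $E[p^2]$. If $pP=Q\in V\setminus0$, then
$$\#\,\mathfrak gQ=[\mathcal K(V,P):\mathcal K(V)].$$

Normalize the valuation of $\mathcal K$ to have value group $\mathbf Z$. The valuation of a point means that of its formal parameter. Let $a\ge1$ be the valuation of the coefficient of degree $p$ in the formal multiplication by $p$.

The valuation $\nu$ of $Q$ is read from the Newton polygon [Se, §1.10], and is given below. It satisfies $\nu\le e/(p-1)<1$. The Newton polygon of the equation $pP=Q$ therefore has a single slope, and $P$ has valuation $\nu/p^2$.

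*Case $a\ge e$.* Here $\nu=e/(p^2-1)$ for all $Q$. So $V$ is irreducible, and wild inertia acts trivially on it. The group $I_w$ acts through a subgroup of a non-split Cartan subgroup, of order at least $(p^2-1)/e$. The valuation of $P$ shows that $p^2$ divides $[\mathcal K(V,P):\mathcal K(V)]$. Hence $\mathfrak gQ=V$ for all $Q\neq0$.

*Case $a<e$.* There is a stable line $C\subset V$ on which $\nu=(e-a)/(p-1)$. Outside $C$ we have $\nu=a/(p^2-p)$. So the character of $I_w$ on $C$ has order at least $(p-1)/e$. Also $p$ divides $[\mathcal K(V):\mathcal K]$, exactly once. The image of $I_w$ thus contains the transvections fixing $C$, and $C$ is the only stable line.

The valuation of $P$ now gives $\mathfrak gQ=V$ for $Q\notin C$, and $\mathfrak gC\ne0$. Since $\mathfrak gC$ is stable, it contains $C$.

Let $\overline v\in V^*$ be the reduction of $v$. In the second case assume that $\overline v(C)\ne0$. In both cases the orbit of $\overline v$ has $\gg p^2$ elements. Moreover $\overline v(\mathfrak gQ)\ne0$ for every $Q\ne0$, which means that $\overline v\circ\mathfrak g=V^*$.

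Raising to $p$-th powers shows that the image of $I_w$ on $E[p^{n+1}]$ contains $1+p^n\mathfrak g$ for all $n\geq1$. Successive approximation then gives $I_wv\supset v+pT_p$. Hence $\operatorname{vol}_p(I_wv)\gg1$.

If $\overline v(C)=0$, consider $T'=\mathbf Z_pv+pT_p$, the lattice attached to $E/C$. The stable line of $T'/pT'$ is $pT_p/pT'$, and it does not contain $v$. Apply the result just proved to $E/C$. As $[T_p:T']=p$, we obtain $\operatorname{vol}_p(I_wv)\gg1/p$. ∎

The next lemma follows an argument of Momose [Mo], in the uniform version of Banwait and Derickx [BD].

**Lemma 10.** *For $p>p_0$, no character of $\Gamma$ occurring in $T/pT$ is trivial on all the groups $I_w$, $w\mid p$.*

*Proof.* Suppose that one is. After inverting it and replacing $E$ by an isogenous curve, we may assume that it is the character $\psi$ of a subgroup $C\subset E[p]$. The character $\psi^{12}$ is everywhere unramified. Class field theory, applied to the ideal $(3)=\prod\mathfrak q^{e_{\mathfrak q}}$, gives
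$$\prod_{\mathfrak q\mid3}\psi(\mathrm{Fr}_{\mathfrak q})^{12e_{\mathfrak q}}=1.$$

Modulo a fixed prime above $p$, each $\psi(\mathrm{Fr}_{\mathfrak q})$ is the reduction of an algebraic integer $\alpha_{\mathfrak q}$, as follows.

- If the reduction at $\mathfrak q$ is potentially good, $\alpha_{\mathfrak q}$ has degree at most $2$ and absolute value $\sqrt{\mathrm N\mathfrak q}$ in every embedding [ST].
- If it is potentially multiplicative, then $\alpha_{\mathfrak q}=\pm\mathrm N\mathfrak q$ when $C=\mu_p$ in the Tate uniformization, and $\alpha_{\mathfrak q}=\pm1$ otherwise.

The number $\prod\alpha_{\mathfrak q}^{12e_{\mathfrak q}}$ lies in a finite set depending only on $d$. For $p$ large it must therefore equal $1$. Taking absolute values shows that at every $\mathfrak q\mid3$ the reduction is potentially multiplicative, with $C\ne\mu_p$. This contradicts (E). ∎

**Lemma 11.** *Let $p>p_0$, and suppose that no place above $p$ is potentially supersingular. There is a subgroup $\Gamma_p\subset\Gamma$ of index at most $2$ such that*
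$$\operatorname{vol}_p(H_pv)\gg p^{-c}\qquad(v\in\Sigma_p),$$
*where $c$ is the largest integer for which $\mathbf Z_pv+p^cT_p$ is $\Gamma_p$-stable. If $\Gamma$ is transitive on the lines of $T/pT$, then $\Gamma_p=\Gamma$.*

*Proof.* Each $I_w$ acts on $T_p$ by triangular matrices. One diagonal character is trivial. The other has image $U\subset\mathbf Z_p^*$, of index at most $12d$.

In the image of $I_w$, choose a nontrivial element of finite order prime to $p$. Taking the commutator with this element is a bijection of the unipotent part. Its centralizer therefore maps isomorphically onto $U$, and has the form
$$A=\{x\mapsto x+(u-1)f(x)\,b\ :\ u\in U\},$$
with $b\in T_p$, $f\in T_p^*$ and $f(b)=1$.

Let $\mathcal A$ be the set of all $\Gamma$-conjugates of these groups, for all $w\mid p$. They generate a closed subgroup $H\subset H_p$, normalized by $\Gamma$.

*The invariants and coinvariants of $H$ on $T/pT$ are zero.* Otherwise they would give a character of $\Gamma$ trivial on every $A$. On $I_w$ it would be the trivial one of the two diagonal characters, contrary to Lemma 10.

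For $n\ge1$, an $H$-stable line of $T/p^nT$ is one of the two eigenlines of any given $A$. It is therefore determined by its reduction modulo $p$. Let $\Gamma_p$ be the subgroup fixing each $H$-stable line of $T/pT$. It has index at most $2$, and it fixes every $H$-stable line of $T/p^nT$. The last assertion of the lemma is clear.

Given $v$, choose $(b_1,f_1,U_1)\in\mathcal A$ with $f_1(v)$ a unit. This is possible because $H$ has no invariants. Put
$$\rho=\max_{(b,f,U)\in\mathcal A}\ |\det(b_1,b)|_p\cdot\max\big(|f(v)|_p,|f(b_1)|_p\big).$$

We claim that $\rho\ge p^{-c}$. Suppose that $\rho\le p^{-n}$ with $n\ge1$, and put $L=\mathbf Z_pb_1+p^nT_p$. Then $L$ is $H$-stable, and $H$ fixes the class of $v$ in $T_p/L$. The character of $H$ on $T_p/L$ is nontrivial modulo $p$, so $v\in L$. Thus $\mathbf Z_pv+p^nT_p=L$ is $\Gamma_p$-stable, and $n\le c$. This proves the claim.

Let $(b_2,f_2,U_2)$ attain the maximum $\rho$. The orbit $Hv$ contains the points
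$$x_u+(u'-1)f_2(x_u)\,b_2,\qquad x_u=v+(u-1)f_1(v)\,b_1\qquad(u\in U_1,\ u'\in U_2).$$
For $u$ outside one class modulo $p$, we have $|f_2(x_u)|_p=\max(|f_2(v)|_p,|f_2(b_1)|_p)$. Fubini's theorem in the basis $(b_1,b_2)$ shows that these points fill a set of volume $\gg\rho$. ∎

### 3.3. Proof of Proposition 7

By (A) and (B), the group $\pm\Gamma$ contains in its image the principal congruence subgroup of $\mathrm{SL}(T)$ of some level $N_0\ll h^\gamma$. Let $\Gamma'$ be the intersection of the groups $\Gamma_p$ of Lemma 11. Only primes dividing $N_0$ contribute, so
$$[\Gamma:\Gamma']\le2^{\omega(N_0)}=h^{o(1)},$$
where $\omega$ counts prime factors. Note that $\Gamma'\supset\Gamma^{(2)}$.

Applying (B) to $\pm\Gamma'$ gives a level $N\ll h^{\gamma+1}$. The orbits of $\pm\Gamma'$ on $\Sigma$ are then unions of classes modulo $N$.

Count the classes in an orbit one prime at a time, taking the primes dividing $N$ in decreasing order. The group $\Gamma_{(p)}$ does not move the components at larger primes. Hence
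$$\operatorname{vol}(\pm\Gamma'v)\ge\prod_{p\mid N}\operatorname{vol}_p(H_pv).$$

Each factor is $\gg|M(v)|_p$. In the cases covered by Lemmas 8 and 11 this is immediate. Suppose instead that some $w\mid p$ is potentially supersingular, with $p>p_0$.

- If the line of $v$ modulo $p$ is $\Gamma$-stable, then $p\mid M(v)$, and Lemma 9 gives $\gg1/p$.
- Otherwise there is a conjugate of $w$ at which this line is not stable, and Lemma 9 gives $\gg1$.

Since $C^{\omega(N)}=h^{o(1)}$ for any constant $C$, this proves assertion 1.

Homothety classes of $\Gamma'$-stable lattices correspond to curves isogenous to $E$ over the fixed field of $\Gamma'$. This field has degree $h^{o(1)}$. Since $E$ has no complex multiplication, $\delta$ is the minimal degree of an isogeny between the corresponding curves.

Apply (C) first with $E_1=E$. An isogeny of degree $n$ changes the Faltings height by at most $\frac12\log n$, so all these curves have Faltings height $\ll h$. A second application of (C) shows that the largest value $\Delta$ of $\delta$ on pairs of stable lattices satisfies
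$$\Delta\le h^{2+o(1)}.$$

The set of these homothety classes is a product $\prod_pX_p$, where $X_p$ is a finite subtree of the Bruhat–Tits tree. We have $\Delta=\prod_pp^{\operatorname{diam}X_p}$.

For $p\le p_0$, Lemma 8 bounds the size of $X_p$. For $p>p_0$, no vertex of $X_p$ has three neighbours. Indeed, in the ordinary and multiplicative cases $I_w$ contains an element whose eigenvalues are distinct modulo $p$. In the supersingular case, Lemma 9 applies to each isogenous curve. So $X_p$ is a segment.

The number of classes is therefore $\ll\prod_p(1+\operatorname{diam}X_p)$. This product is the number of divisors of $\Delta$, which is $h^{o(1)}$. As $T/L_v$ is cyclic, $L_v$ is determined by its homothety class. This proves assertion 2.

Finally, the three distances between three points of a segment add up to at most twice its length. So the triple product in assertion 3 is $\ll\Delta^2$. ∎

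## 4. An application of the product formula

We keep $\Gamma'$ and $N$ as in Proposition 7. For a primitive vector $\lambda\in\Lambda_\sigma$, put
$$Y(\lambda)=\frac{M(\iota_\sigma\lambda)}{|\lambda|^2}.$$
The vector $\lambda$ is primitive in the lattice $\iota_\sigma^{-1}(L_{\iota_\sigma\lambda})$. When this lattice is rescaled to covolume $1$, the length of $\lambda$ becomes $Y(\lambda)^{-1/2}$.

**Lemma 12.** *In a plane lattice of covolume $M$, at most one pair $\pm\lambda$ of primitive vectors has length less than $\sqrt M$. For $r\ge\sqrt M$, there are $O(r^2/M)$ primitive vectors of length at most $r$.*

*Proof.* Two independent vectors span a triangle of area at least $M/2$. If the primitive vectors in a disc are ordered by argument, the triangles spanned by consecutive vectors do not overlap. ∎

The following argument is close in spirit to the averaging of local heights by Hindry and Silverman [HS], and to Runge's method as used by Bilu and Parent [BP].

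**Proposition 13.** *Let $O=\pm\Gamma'v$ be an orbit containing no Tate vector. If $h$ is large enough in terms of $d$, there are an embedding $\sigma$ and a primitive $\lambda\in\Lambda_\sigma$ with*
$$\iota_\sigma\lambda\in O\qquad\text{and}\qquad Y(\lambda)\ge h^{1-o(1)}.$$

*Proof.* Put $M=M(v)$ and $\mu=\operatorname{vol}(O)$. Since $O\subset L_v$ is a union of classes modulo $N$, we have $M\mid N$ and $\mu\ll1/M$. Let $Y_*$ be the largest value of $Y(\lambda)$ over the pairs $(\sigma,\lambda)$ with $\iota_\sigma\lambda\in O$.

Let $1_O$ be the indicator function of the image of $O$ in $T/NT$. Put $\Phi=Z_2^{-1}1_O$, with the notation of Lemma 5, and expand
$$\Phi(u)=\sum_{P\in E[N]}c(P)\,\mathbf e(u(P)).$$
The function $[m]1_O$ is zero unless $m$ is prime to $N$. In that case it has the same mean as $1_O$. It follows that
$$|\Phi|\le2,\qquad c(0)=\mu/\zeta(2),\qquad|c(P)|\le2\mu .$$
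It also follows that $\Phi(mu)\ne0$ implies $u\in L_v$.

Let $\ell_w$ be the Néron function at a place $w$ of $K(E[N])$, normalized independently of the model [Si, Chapter VI]. Extend each $w$ to $\overline{\mathbf Q}$. Let $n_w$ be the local degree divided by the global degree, so that $h(j)=\sum_wn_w\log^+|j|_w$. Torsion points have canonical height $0$, so
$$\sum_wn_wA_w=0,\qquad\text{where}\quad A_w=\sum_{P\in E[N]\setminus0}c(P)\,\ell_w(P). \tag{7}$$

*Finite places.* We have
$$\ell_w(P)=\tfrac12\overline B_2(v_w(P))\log|j|_w+i_w(P),$$
the first term being present only at Tate places. The intersection term satisfies $i_w\ge0$ and $\sum_{P\in E[N]\setminus0}i_w(P)=-\log|N|_w$.

The Fourier series of $\overline B_2$ gives
$$\sum_{P\ne0}c(P)\cdot\tfrac12\overline B_2(v_w(P))=\frac{Z_2\Phi(v_w)}{2\pi^2}-\frac{c(0)}{12}=-\frac{\mu}{2\pi^2},$$
because $v_w\notin O$. Hence
$$\sum_{w\nmid\infty}n_wA_w\le-\frac{\mu}{2\pi^2}\sum_{w\nmid\infty}n_w\log^+|j|_w+2\mu\log N. \tag{8}$$

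*Infinite places.* Identify $\Lambda=\Lambda_\sigma$ with its image in $T$. Let $y^{-1/2}$ be the length of its shortest nonzero vector. Then $2\pi y=\log^+|\sigma j|+O(1)$, and so $y\ll h$. Kronecker's second limit formula gives
$$2\pi A_\sigma=\lim_{s\to1^+}\sum_{\lambda\ne0}\frac{\Phi(\lambda)-c(0)}{|\lambda|^{2s}}.$$

The numerator is bounded, and has sum zero on each fundamental cell of $N\Lambda$. The cells can be chosen of diameter $\varrho\ll N\sqrt h$. So the sum of the numerator over a disc of radius $r\ge\varrho$ is $O(r\varrho)$. Put $R=N^3h$. Partial summation gives
$$2\pi A_\sigma=\sum_{0<|\lambda|\le R}\frac{\Phi(\lambda)}{|\lambda|^2}-c(0)\sum_{0<|\lambda|\le R}\frac1{|\lambda|^2}+O(1/M).$$
The second sum is at least $2y$.

In the first sum, group the multiples of each primitive $\lambda$. Only vectors $\lambda\in L_v$ contribute, and for these
$$\sum_{1\le m\le R/|\lambda|}\frac{\Phi(m\lambda)}{m^2}=1_O(\lambda)+O(|\lambda|/R).$$
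Apply Lemma 12 to $\Lambda\cap L_v$, which has covolume $M$. The error terms contribute $\ll R^{-1}(\sqrt y+R/M)\ll1/M$. The main terms contribute at most $2Y_*/M+O(\log R/M)$. Therefore
$$2\pi A_\sigma\le\frac{2Y_*}{M}-\frac{\mu}{\pi\zeta(2)}\log^+|\sigma j|+O\Big(\frac{\log R}{M}\Big). \tag{9}$$

Insert (8) and (9) in (7), and use $\log R\ll\log h$. We obtain
$$Y_*+\log h\gg M\mu\,h(j).$$
By Proposition 7, $M\mu\ge h^{-o(1)}$. The result follows. ∎

## 5. Curves of bounded degree

**Lemma 14.** *Let $\lambda,\lambda'\in\Lambda_\sigma$ be primitive and non-proportional, making an angle $\theta$. Let $L,L'$ be the lattices attached to $\iota_\sigma\lambda$ and $\iota_\sigma\lambda'$. Then*
$$Y(\lambda)Y(\lambda')\le\delta(L,L')\sin^2\theta .$$

*Proof.* Let $M,M'$ be the indices of $L,L'$ in $T$. Choose $r\in\mathbf Q^*$ such that $rL'\subset L$ has index $\delta=\delta(L,L')$. Then $r^2M'=\delta M$.

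The vectors $\lambda$ and $r\lambda'$ are independent and lie in a lattice of covolume $M$. Hence $r^2|\lambda|^2|\lambda'|^2\sin^2\theta\ge M^2$, which is the assertion. ∎

*Proof of Theorem 2.* There are only finitely many CM invariants of degree at most $d$. By Northcott's theorem, it is enough to bound $h$ in terms of $d$, for $E$ without complex multiplication such that $\mathcal N_k\ne0$ for some $k\geq1$. Suppose that $h$ is large.

Put $s=(k+2)/2\ge3/2$. Scale a nonzero $\phi\in\mathcal N_k$ so that
$$\max_{v\in\Sigma}\ |\phi(v)|\,M(v)^{-s}=1,$$
and let $v_1$ attain the maximum. The set of Tate vectors is stable under $\pm\Gamma$, and $\phi$ vanishes on it. So the orbit $\pm\Gamma'v_1$ contains no Tate vector.

Proposition 13 provides $\sigma$ and $\lambda_1$ with $\iota_\sigma\lambda_1\in\pm\Gamma'v_1$ and
$$Y_1:=Y(\lambda_1)\ge h^{1-o(1)}.$$
By (4), we may change $\sigma$ by an element of $\Gamma'$, and $\lambda_1$ by a sign, so that $\iota_\sigma\lambda_1=v_1$. This does not affect $Y_1$.

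Consider the relation (5) at this $\sigma$. The term of $\lambda$ has norm at most $Y(\lambda)^s$, with equality for $\lambda_1$. The terms of $\lambda$ and $-\lambda$ are equal.

Let $\lambda_2\ne\pm\lambda_1$ be a primitive vector for which $Y_2=Y(\lambda_2)$ is largest. Let $Y_3$ be the largest value of $Y$ outside $\pm\lambda_1,\pm\lambda_2$. Let $\theta$ be the angle between $\lambda_1$ and $\lambda_2$.

Sort the primitive vectors according to their lattice $L_v$. There are $n=h^{o(1)}$ such lattices. By Lemma 12, each has at most one pair of vectors with $Y>1$, and its other vectors satisfy
$$\sum Y^s\le\sum Y^{3/2}\ll1.$$
Hence (5) gives $Y_1^s\ll n\max(1,Y_2)^s$, with a constant independent of $k$. Taking $s$-th roots, we find
$$Y_2\ge h^{1-o(1)}.$$

We now use Lemma 14 and assertion 3 of Proposition 7. Applied to the pair $\lambda_1,\lambda_2$, they give
$$\sin^2\theta\ge Y_1Y_2\,h^{-2-o(1)}\ge h^{-o(1)}.$$
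Applied to the three pairs, they give $(Y_1Y_2Y_3)^2\le h^{4+o(1)}$, so that
$$Y_3\le h^{o(1)}.$$

Thus (5) has, up to sign, exactly two large terms, and their directions are well separated. Let $l$ be a real linear form of norm $1$ vanishing at $\lambda_2$. Applying $l^{\otimes k}$ to (5) removes the term of $\lambda_2$, and leaves
$$Y_1^s\,|\sin\theta|^k\ll n\max(1,Y_3)^s .$$
Since $k\le2s$, this implies $Y_1\sin^2\theta\ll n\max(1,Y_3)$, that is,
$$h^{1-o(1)}\le h^{o(1)}.$$
So $h$ is bounded in terms of $d$ alone. ∎

## 6. Questions and perspectives

An exotic relation on $E$ yields exotic relations on the curves isogenous to $E$, so the restriction on the degree in Theorem 2 cannot simply be removed. Are there only finitely many isogeny classes of non-CM curves over $\overline{\mathbf Q}$ carrying an exotic relation?

It would be interesting to determine the exceptional invariants for $d=1$. For these curves, Beĭlinson's conjecture predicts that $\mathrm{Ex}_1(E)$ is spanned by rational divisors, and that these give relations in $K_2^{(2)}(E)$. By Theorems 1 and 2, injectivity of the regulator on the integral part of $\mathcal B(E)$, for all non-CM curves over $\mathbf Q$ and over all number fields, amounts to finitely many such identities.

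## Bibliography

[Ba] H. Bass, *Generators and relations for cyclotomic units*, Nagoya Math. J. 27 (1966).

[BD] B. Banwait, M. Derickx, *Towards strong uniformity for isogenies of prime degree*, arXiv:2302.08350.

[Be] A. Beĭlinson, *Higher regulators of modular curves*, Contemp. Math. 55 (1986).

[Ber] M.-J. Bertin, *Mesure de Mahler et régulateur elliptique : preuve de deux relations « exotiques »*, CRM Proc. Lecture Notes 36 (2004).

[BG] S. Bloch, D. Grayson, *$K_2$ and $L$-functions of elliptic curves: computer calculations*, Contemp. Math. 55 (1986).

[Bl] S. Bloch, *Higher regulators, algebraic $K$-theory, and zeta functions of elliptic curves*, CRM Monograph Series 11 (2000).

[Bo] A. Bourdon, *On the finiteness of isolated $j$-invariants for $X_1(N)$*, arXiv:2608.19354.

[BP] Y. Bilu, P. Parent, *Serre's uniformity problem in the split Cartan case*, Ann. of Math. 173 (2011).

[Br] F. Brunault, *Étude de la valeur en $s=2$ de la fonction $L$ d'une courbe elliptique*, thèse, Université Paris 7 (2005).

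[CP] P. L. Clark, P. Pollack, *Pursuing polynomial bounds on torsion*, arXiv:1705.10401.

[CT] A. Cadoret, A. Tamagawa, *A uniform open image theorem for $\ell$-adic representations II*, Duke Math. J. 162 (2013).

[De] C. Deninger, *Higher regulators and Hecke $L$-series of imaginary quadratic fields I*, Invent. Math. 96 (1989).

[Fu] L. Furio, *Effective bounds for adelic Galois representations attached to elliptic curves over the rationals*, arXiv:2412.10340.

[Ga] H. Garland, *A finiteness theorem for $K_2$ of a number field*, Ann. of Math. 94 (1971).

[GHLL] A. Graham, A. Horawa, P. Lack, Z. Luo, *Classes in $K_2$ of universal elliptic curves*, arXiv:2612.27556.

[GL] A. Goncharov, A. Levin, *Zagier's conjecture on $L(E,2)$*, Invent. Math. 132 (1998).

[GR] É. Gaudron, G. Rémond, *Théorème des périodes et degrés minimaux d'isogénies*, Comment. Math. Helv. 89 (2014).

[HS] M. Hindry, J. Silverman, *Sur le nombre de points de torsion rationnels sur une courbe elliptique*, C. R. Acad. Sci. Paris 329 (1999).

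[Ku] D. Kubert, *The universal ordinary distribution*, Bull. Soc. Math. France 107 (1979).

[La] H. Larcher, *The cusp amplitudes of the congruence subgroups of the classical modular group*, Illinois J. Math. 26 (1982).

[Lo] D. Lombardo, *Bounds for Serre's open image theorem for elliptic curves over number fields*, Algebra Number Theory 9 (2015).

[Mel] A. Mellit, *Elliptic dilogarithms and parallel lines*, J. Number Theory 204 (2019).

[Mer] L. Merel, *Bornes pour la torsion des courbes elliptiques sur les corps de nombres*, Invent. Math. 124 (1996).

[Mo] F. Momose, *Isogenies of prime degree over number fields*, Compositio Math. 97 (1995).

[Pa] P. Parent, *Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres*, J. reine angew. Math. 506 (1999).

[Se] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).

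[Si] J. Silverman, *Advanced topics in the arithmetic of elliptic curves*, Grad. Texts in Math. 151 (1994).

[SS] N. Schappacher, A. Scholl, *The boundary of the Eisenstein symbol*, Math. Ann. 290 (1991).

[ST] J.-P. Serre, J. Tate, *Good reduction of abelian varieties*, Ann. of Math. 88 (1968).
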